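\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\un}{\underline{n}}
\newcommand{\uk}{\underline{k}}
\newcommand{\ut}{\underline{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Hur}{\mathrm{Hur}}
\newcommand{\CHur}{\mathrm{CHur}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\inv}{inv}
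\DeclareMathOperator{\wt}{wt}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Malle's conjecture for arbitrary heights]{Malle's conjecture for arbitrary heights over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group and $K$ a global function field with $q$ constants, where $q$ is coprime to $|G|$ and large in terms of $|G|$. We count the $G$-extensions of $K$ with a power-saving error term, for every height and with arbitrary local conditions at finitely many places. The leading constant is the one conjectured by Loughran and Santens, also for unbalanced heights, where it is an infinite sum of Euler products. The proof determines the stable components of Hurwitz spaces over an arbitrary curve, with their Frobenius action, and continues the multi-height zeta function past its first poles.
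\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Malle's conjecture \cite{Mal} predicts the growth of the number of extensions of a global field with a given Galois group $G$, ordered by discriminant. Loughran and Santens \cite{LS24,LS26} have extended it to a conjecture which allows general heights and local conditions, and which specifies the leading constant. A height is \emph{balanced} if its conjugacy classes of least weight generate $G$. The predicted constant is then a finite sum of Euler products. For other heights, such as the discriminant for a wreath product $S_n\wr H$, it is an infinite sum.

Over $\F_q(t)$, with $q$ large and coprime to $|G|$, the problem can be approached through the homology of Hurwitz spaces, following Ellenberg--Venkatesh--Westerland \cite{EVW16}. In this way Ellenberg--Tran--Westerland \cite{ETW} proved the upper bound up to logarithms, and Landesman--Levy \cite{LL1} found the exact order of magnitude. Building on \cite{LL1,LL2}, Santens \cite{San} obtained an asymptotic formula with an explicit constant. His theorem has four limitations: the base field is $\F_q(t)$, the classes of least weight must generate $G/Z(G)$, local conditions are allowed only at $\infty$, and the error term saves only a logarithm. We remove all four.

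We begin with a special case. Let $X$ be a smooth projective geometrically connected curve over $\F_q$, with function field $K$, and let $G\neq1$ have order coprime to $q$. A \emph{sector} is an orbit of conjugation and Frobenius on the non-trivial elements of $G(-1)=\Hom(\hat\Z(1),G)$. At a ramified place $v$, a $G$-cover of $X$ determines a sector $\rho_v$, its \emph{type}. Give each sector $c$ a weight $f(c)\in\Z_{>0}$. Put $a=1/\min f$, let $b$ be the number of sectors of least weight, and let $M\subset G$ be the normal subgroup they generate. Let $N_f(d)$ be the number of isomorphism classes of geometrically connected $G$-covers of $X$ with $\sum_vf(\rho_v)\deg v=d$.

\begin{theorem}\label{thm:simple}
Suppose that $q\ge(2|G|)^{16|G|^2}$. There are $\varepsilon>0$ and a quasi-polynomial $P$ of degree $b-1$ such that
\[
N_f(d)=P(d)\,q^{ad}+O(q^{(a-\varepsilon)d}).
\]
The mean value of the leading coefficient of $P$ is the positive number
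\[
\frac{a^b\,|Z(G)|}{(b-1)!\,|Z(G/M)|\,|\Hom(M/[G,M],\F_q^\times)|}
\sum_\theta|\cB_0(\cG_\theta)|\;\tau_\theta\bigl(\cG_\theta[\mathbf A_K]^{\cB_0}\bigr).
\]
Here $\theta$ runs over the isomorphism classes of geometrically connected $G/M$-covers, $\cG_\theta$ is the gerbe of lifts of $\theta$ to $G$, and $\cB_0(\cG_\theta)\subset\Br\cG_\theta/\Br K$ consists of the classes unramified along the sectors of least weight. The last factor is the Tamagawa volume of the Brauer--Manin set.
\end{theorem}

This is the constant of \cite[Conj.~9.1 and 9.6]{LS24}, normalised for function fields as in \cite{San}; see also \cite[Conj.~7.16]{LS26}. Over a general curve, asymptotic formulas were known for special groups, notably abelian groups \cite{Wri,He} and $S_n$ with $n\le5$ \cite{BSW}. For $S_n$-extensions of $\F_q(t)$ with squarefree discriminant, Ma \cite{Ma} has obtained much stronger power savings than ours.

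\subsection{Finer results}\label{sec:finer}
We also allow local conditions and twisted forms of $G$, and we determine the leading coefficient itself rather than its mean.

A \emph{tame gerbe} $\cG$ over $K$ with band $G$ is given by an exact sequence of finite groups $1\to G\to E\to Q\to1$, with $|G|$ coprime to $q$, and a surjection $\psi:\Gamma_K\to Q$ which is everywhere tamely ramified. For $L=K$ or $K_v$, let $\cG[L]$ be the set of $G$-conjugacy classes of continuous lifts $\varphi:\Gamma_L\to E$ of $\psi$, and let $\Aut\varphi$ be the centraliser of $\varphi$ in $G$. Every lift is tamely ramified. A lift over $K$ is \emph{geometrically connected} if $\varphi(\Gamma_{K\bar\F_q})\supset G$. Taking $E=G\rtimes Q$ gives $BG$ for any finite \'etale group scheme of order coprime to $q$ with tame splitting field. This includes the group schemes over $\F_q$ treated in \cite{San}.

The group $\cE=E\times_Q\Gamma_K$ acts on $G(-1)$ by $(x\gamma)(\zeta)=x\,\gamma(x^{-1}\zeta)\,x^{-1}$. The \emph{sectors} of $\cG$ are the orbits other than $\{1\}$. A sector $c$ splits into $\nu_c$ orbits under $E\times_Q\Gamma_{K\bar\F_q}$, called \emph{geometric sectors}. If $\psi$ is unramified at $v$ and the lift $\varphi_v$ is ramified, then the restriction of $\varphi_v$ to inertia lies in a sector $c$, its \emph{type}, and $\nu_c\mid\deg v$.

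Fix a finite set $S$ of places, with $\deg S\ge3$, containing those ramified in $\psi$. Choose weights $f$ on the sectors, and define $a,b,M$ as above. Choose functions $h_v:\cG[K_v]\to\N$ and subsets $\Omega_v\subset\cG[K_v]$. They are arbitrary for $v\in S$. For $v\notin S$ we take $\Omega_v=\cG[K_v]$, with $h_v=f(c)\deg v$ on lifts of type $c$ and $h_v=0$ on unramified lifts. Put
\[
N(d)=\sum_\varphi\frac1{|\Aut\varphi|},
\]
summed over the geometrically connected $\varphi\in\cG[K]$ with $\varphi_v\in\Omega_v$ for all $v$ and $\sum_vh_v(\varphi_v)=d$.

A geometrically connected lift $\theta$ of $\psi$ to $E/M$ defines a tame gerbe $\cG_\theta$ with band $M$, and a Galois module $\hat M_\theta=\Hom(M,\bar\F_q^\times)$. We pull $h_v$ and $\Omega_v$ back to $\cG_\theta[K_v]$. For $\ell\in\Q/\Z$, let $\cB_\ell(\cG_\theta)\subset\Br\cG_\theta/\Br K$ be the finite set of classes with constant residue $\ell$ along the sectors of least weight (Definition~\ref{def:brauer}). For $\alpha\in\Q/\Z$ and $\beta\in\cB_{a^{-1}\alpha}(\cG_\theta)$ put
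\[
\hat\tau_{\theta,\alpha}(\beta)=(\zeta_X^*)^b\prod_v(1-q_v^{-1})^b
\sum_{\substack{\varphi_v\in\cG_\theta[K_v]\\ \varphi_v\in\Omega_v}}
\frac{e\bigl(\inv_v\beta(\varphi_v)-\alpha h_v(\varphi_v)\bigr)}{|\Aut\varphi_v|\;q^{ah_v(\varphi_v)}},
\]
where $e(x)=e^{2\pi ix}$, $q_v=q^{\deg v}$ and $\zeta_X^*=\lim_{t\to1/q}(1-qt)\zeta_X(t)$. Replacing the numerators by $1$ gives the product measure $\tau_\theta$ of Theorem~\ref{thm:simple}.

\begin{theorem}\label{thm:main}
Let $\cG$ be a tame gerbe with band $G\ne1$, and suppose that $q\ge(2|G|)^{16|G|^2}$. Put $\delta=1/(8|G|^2)$ and $\nu=\operatorname{lcm}_c\nu_c$. Then
\[
N(d)=\sum_wP_w(d)\,q^{d/w}+O(q^{(1-\delta)ad}).
\]
Here $w$ runs over the values of $f$, and $P_w$ is a quasi-polynomial of degree less than $|f^{-1}(w)|$ and period dividing $w\nu|G|^2$. The coefficient of $d^{b-1}$ in $P_{1/a}(d)$ is
\begin{equation}\label{eq:constant}
\frac{a^b}{(b-1)!}\sum_\theta\frac1{|\Aut\theta|\,|\hat M_\theta(K)|}
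\sum_{\alpha\in\Q/\Z}e(d\alpha)\sum_{\beta\in\cB_{a^{-1}\alpha}(\cG_\theta)}\hat\tau_{\theta,\alpha}(\beta).
\end{equation}
The inner sums are finite, and the sum over the conjugacy classes of geometrically connected $\theta$ converges absolutely. The mean of \eqref{eq:constant} is positive if and only if some element of $\cG[K]$ satisfies the local conditions.
\end{theorem}

The error term comes from a statement which involves no height. Fix $\varphi_S\in\prod_{v\in S}\cG[K_v]$. For a tuple $\un=(n_c)$ indexed by the sectors, let $N(\varphi_S,\un)$ be the sum of $1/|\Aut\varphi|$ over the geometrically connected $\varphi\in\cG[K]$ which restrict to $\varphi_S$, and whose places of type $c$ outside $S$ have total degree $\nu_cn_c$ for every $c$.

\begin{theorem}\label{thm:multi}
Under the hypotheses of Theorem~\ref{thm:main}, the power series
\[
\prod_c\bigl(1-(qt_c)^{\nu_c|G|^2}\bigr)\cdot\sum_{\un}N(\varphi_S,\un)\prod_ct_c^{\nu_cn_c}
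\]
converges absolutely when $|t_c|<2q^{-1+\delta}$ for all $c$.
\end{theorem}

Extensions which enlarge the constant field were left open in \cite{San}, because the height becomes unbalanced on them. We can now count them too.

\begin{corollary}\label{cor:all}
Let $1\neq G\subset S_n$ be transitive, with least index $1/a$, and let $q\ge(2|G|)^{16|G|^2}$ be coprime to $|G|$. The number of degree $n$ extensions of $K$ with Galois group $G$ and discriminant of degree $d$ is $P(d)q^{ad}+O(q^{(a-\varepsilon)d})$, for some $\varepsilon>0$ and some non-zero quasi-polynomial $P$.
\end{corollary}

\begin{remark}
The period $a^{-1}|G|^2$ stated in \cite{San} needs the extra factor $\nu$. For $G=\Z/3\Z$, $q\equiv2\bmod3$ and $f=1$, every ramified place has even degree, so the period is even; compare \cite[\S1.1]{LL1}.
\end{remark}

\subsection{Structure of the argument}
We freeze the branch points outside a chosen set of sectors, together with the quotient cover $\theta$, and count the lifts of $\theta$. The frozen points become punctures. We therefore need Hurwitz spaces over arbitrary punctured curves, with estimates uniform in the punctures.

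Section~\ref{sec:top} computes their homology in a range independent of the surface. Section~\ref{sec:comp} classifies their components and expresses the number fixed by Frobenius as a character sum over a Brauer group. Such a description was identified in \cite{San} as the missing step for general curves and local conditions. The duality between components and Brauer classes is the idea of \cite{San}, where it is proved for the affine line.

Section~\ref{sec:count} uses the resulting point count twice. Letting one sector move at a time, and combining the estimates, gives Theorem~\ref{thm:multi}. This is a coefficientwise form of the convexity argument for multiple Dirichlet series, which Alberts--Bucur \cite{AB} have applied to Malle's conjecture. Letting the sectors of least weight move together then identifies the constant. For the method of summing over $\theta$ in the number field case, see \cite{ALWW}.

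\subsection{Possible extensions}
The full conjecture has no lower bound on $q$, and we do not prove it for small $q$. That case would realise every group of order coprime to $q$ regularly over $\F_q(t)$, and our method would need cancellation in the unstable cohomology. We also do not treat group schemes with wildly ramified splitting field, since we lift $\psi$ to characteristic zero. These occur only if the characteristic divides $|\Aut G|$. We have not optimised $\delta$ or the bound on $q$.

\subsection{Notations and conventions}
Let $p$ be the characteristic and $g_X$ the genus of $X$. We write $\mu=\bar\F_q^\times$ and $\hat\Z(1)=\varprojlim_{p\nmid n}\mu_n$, so that $\mu(-1)$ is the prime-to-$p$ part of $\Q/\Z$. A quasi-polynomial is a polynomial with periodic coefficients. Euler products are ordered by degree. Homology has complex coefficients unless stated otherwise, and $0\in\N$.

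\section{Topology}\label{sec:top}

\subsection{Hurwitz spaces}
In this section $1\to M\to E\to Q\to1$ is an exact sequence of finite groups, $m=|M|\ge2$, and $C\subset M\setminus\{1\}$ is a generating set stable under conjugation by $E$. Let $\Sigma$ be a compact connected oriented surface with non-empty boundary. Let $O\subset\partial\Sigma$ be a finite set meeting every boundary circle, and $\psi:\pi_1(\Sigma,O)\to Q$ a homomorphism from the fundamental groupoid.

A \emph{lift} consists of a finite set $D$ of interior points and a homomorphism $\varphi:\pi_1(\Sigma\setminus D,O)\to E$ over $\psi$ whose monodromy around each point of $D$ lies in $C$. It is \emph{connected} if its monodromy group $\varphi(\pi_1(\Sigma\setminus D,o))$ contains $M$. The lifts form a covering space $\Hur(\Sigma)$ of the configuration space of $\Sigma$, and the connected ones form a union of components $\CHur(\Sigma)$. Adding a point to $O$ replaces these spaces by $m$ disjoint copies.

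The $Q$-set $C/M$ of $M$-conjugacy classes defines a covering $\cC\to\Sigma$, whose components we call \emph{sectors}. The monodromy of a lift gives each point of $D$ a \emph{colour} in its fibre of $\cC$. Let $\Conf_{\un}(\Sigma)$ be the space of coloured configurations with $n_c$ points in each sector $c$. It is connected, being the complement of a subset of codimension two in a product of symmetric powers of connected surfaces. Let $\CHur_{\un}(\Sigma)$ be the part of $\CHur(\Sigma)$ above it.

\begin{theorem}\label{thm:homology}
If $\min_cn_c\ge2m(i+2)$, then $\HH_i(Z)\to\HH_i(\Conf_{\un}(\Sigma))$ is an isomorphism for every component $Z$ of $\CHur_{\un}(\Sigma)$.
\end{theorem}

Results of this kind for Hurwitz modules are due to Landesman--Levy \cite[Thms.~1.4.8 and 1.4.9]{LL2}. We give a proof because we need an explicit range independent of $\Sigma$ and $\psi$. From their work we use only the stable homology of the disc.

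\subsection{Stability}
For $g\in C$, inserting a point with monodromy $g$ from the boundary, on a chosen side of a base point $o$, defines a \emph{stabilisation map} $s_g$. Let $c$ be the sector of the new point.

\begin{proposition}\label{prop:stability}
If $n_c\ge2m(i+2)$, then $s_g:\HH_i(\CHur_{\un-1_c}(\Sigma))\to\HH_i(\CHur_{\un}(\Sigma))$ is an isomorphism.
\end{proposition}

Fix a lift $(D,\varphi)$ and put $n=n_c$. Let $\Delta\subset O$ be a non-empty set of points on one boundary circle, at each of which the colour of $g$ lies in $c$. An \emph{arc} is an isotopy class of embedded arcs from $\Delta$ to a point of $D$ in the sector $c$, with interior disjoint from $D\cup\partial\Sigma$. Its \emph{label} is the monodromy around its endpoint, computed along the arc. Let $\cA$ be the complex whose simplices are the sets of arcs which can be made disjoint outside $\Delta$.

We grade chains by their number of vertices, and write $h_k=\tilde\HH_{k-1}$. Hatcher and Wahl \cite[Prop.~7.2]{HW} prove that $\cA$ is $(n-2)$-connected, so $h_k(\cA)=0$ for $k<n$. Cutting along a simplex $\sigma$ gives data $\Sigma_\sigma$ of the same kind, with $n-|\sigma|$ in place of $n$ and with $\Delta$ replaced by its preimage. The link of $\sigma$ is $\cA(\Sigma_\sigma)$.

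Let $\cA^\circ\subset\cA$ consist of those $\sigma$ for which cutting along $\sigma$ does not increase the number of components of the $E$-cover defined by $\varphi$. Let $\cA^g\subset\cA^\circ$ be the full subcomplex on the arcs with label $g$.

\begin{lemma}\label{lem:arcs1}
If the monodromy group of $\varphi$ meets $M$ in a group of order $m'$, then $h_k(\cA^\circ)=0$ for $k<n-\log_2m'$.
\end{lemma}

\begin{proof}
We use induction on $m'$. Call an arc of $\sigma$ \emph{essential} if one of its preimages has different components of the cover of $\Sigma_\sigma$ on its two sides. Let $\tau\subset\sigma$ be the set of essential arcs. Regluing the other arcs joins no components. Hence every arc of $\tau$ is essential in $\tau$, and $\sigma\setminus\tau\in\cA^\circ(\Sigma_\tau)$. These two properties characterise $\tau$.

Filter the chains of $\cA$ by the number of components. The lowest piece is the chain complex of $\cA^\circ$. The other graded pieces are sums of chain complexes of $\cA^\circ(\Sigma_\tau)$, shifted by $|\tau|$, with $\tau\ne\emptyset$ consisting of essential arcs. Cutting along such a $\tau$ replaces $m'$ by a proper divisor, since it does not change the monodromy group of $\psi$. By induction $h_k(\cA,\cA^\circ)=0$ for $k<n-\log_2m'+1$. The long exact sequence of the pair finishes the proof.
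\end{proof}

\begin{lemma}\label{lem:arcs2}
If $\varphi$ is connected and $n\ge2m(k+1)$, then $h_k(\cA^g)=0$.
\end{lemma}

\begin{proof}
We use induction on $k$, for all data at once. The first two steps need only $n\ge2mk+m$.

\emph{Step 1.} Choose $o\in\Delta$ and filter $\cA^g$ by the number $j$ of arcs which do not start at $o$. For $j\ge1$, the $j$th graded piece contributes to degree $k$ a sum of groups $h_{k-j}(\cA^g(\Sigma_\tau))$, formed with $\Delta=\{o\}$ and $|\tau|=j$. These vanish by induction. So every class in $h_k(\cA^g)$ is represented by a cycle whose arcs all start at $o$.

\emph{Step 2.} Filter $\cA^\circ$ by the number of arcs with label different from $g$. This gives a spectral sequence
\[
E^1_{j,l}=\bigoplus_{|\tau|=j}h_l(\cA^g(\Sigma_\tau))\Longrightarrow h_{j+l}(\cA^\circ),
\]
where $\tau\in\cA^\circ$ has no label $g$. The abutment vanishes in degree $k$ by Lemma~\ref{lem:arcs1}, and $E^1_{j,k+1-j}=0$ for $j\ge2$ by induction. Hence $h_k(\cA^g)$ is spanned by the images of the groups $h_k(\cA^g(\Sigma_\xi))$, for vertices $\xi$ of $\cA^\circ$.

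Alternate these steps, always choosing the leftmost copy of $o$, until $m$ arcs have been cut. We are reduced to the following situation. There is a simplex $\tau\in\cA^\circ$ of $m$ arcs starting at $o$, and a cycle $z$ of $\cA^g(\Sigma_\tau)$ whose arcs leave $o$ to the left of $\tau$. We must show that $z$ bounds in $\cA^g$.

\emph{Step 3.} Two of the $m+1$ partial products of the labels of $\tau$ coincide. So some non-empty run of consecutive arcs of $\tau$ has trivial total monodromy. Enclose the endpoints of this run in a disc $\DD$ in a thin neighbourhood of the run, disjoint from the arcs of $z$. The restriction of $\varphi$ to the outside of $\DD$ extends to a lift $\bar\varphi$ unbranched on $\DD$.

Represent the arcs of $z$ in minimal position, and shrink $\DD$ until it is very small. Let $u_t$, $0\le t\le1$, be an isotopy fixing $\partial\Sigma$ and $D\setminus\DD$ which drags $\DD$ around a generic loop $\gamma$, with $u_1|_\DD$ the identity. Whenever $u_t(\DD)$ misses the arcs of $z$, put $z_t=u_t^{-1}(z)$. This is a cycle of $\cA^g$. Indeed, the labels of arcs missing $\DD$ can be computed with $\bar\varphi$, the lift $\bar\varphi$ stays connected after cutting along any simplex of $z$, and $u_t$ preserves $\bar\varphi$.

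The cycle $z_t$ changes only when the disc crosses an arc $\xi$ of $z$. Write $z=\xi*w+z'$, where $z'$ does not involve $\xi$. Then $w$ is a cycle of degree $k-1$ in $\cA^g(\Sigma_{\tau\cup\xi})$. Since $n-m-1\ge2mk$, induction gives $w=\partial y$ in that complex. The arcs of $y$ miss $\xi$, so they can be kept away from the crossing. Let $\xi^-$ and $\xi^+$ be the arcs $u_t^{-1}(\xi)$ before and after the crossing. The change in $z_t$ is
\[
(\xi^+-\xi^-)*u_t^{-1}(w)=-\partial\bigl((\xi^+-\xi^-)*u_t^{-1}(y)\bigr).
\]
Thus $z_1$ is homologous to $z$ in $\cA^g$.

Let $\eta$ be an arc of the run. The arc $u_1^{-1}(\eta)$ misses the arcs of $z_1$, and its label is that of $\eta$ conjugated by $\bar\varphi(\gamma)^{\pm1}$. As $\bar\varphi$ is connected, we can choose $\gamma$ so that this label is $g$. For every simplex $\sigma$ of $z$, the lift $\bar\varphi$ is connected on the complement of $\sigma\cup\eta\cup\DD$. So $z_1$ lies in the star of the vertex $u_1^{-1}(\eta)$ of $\cA^g$, and is a boundary.
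\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stability}]
This is now the usual argument, as in \cite[\S7]{HW}. Take $\Delta=\{o\}$. The surface braid group acts on the sum, over the connected lifts of multidegree $\un$, of the chain complexes of $\cA^g$. It is transitive on systems of $j$ disjoint arcs from $o$ to $D$, and the stabiliser is the braid group of the cut surface. Shapiro's lemma gives a spectral sequence with $E^1_{j,i}=\HH_i(\CHur_{\un-j1_c}(\Sigma))$ for $j\ge0$. By Lemma~\ref{lem:arcs2} it converges to zero in total degrees at most $n_c/(2m)-1$.

The face maps differ by braids on the $j$ points with label $g$, which commute with the stabiliser and fix the lift. So all of them induce $s_g$, and $d^1$ is $s_g$ for odd $j$ and zero for even $j$. Let $n_c\ge2m(i+2)$. Induction on $i$ gives $E^2_{j,i-r+1}=0$ for $r\ge2$ and $j\le r+1$, because $2m(r-1)\ge r+1$. Hence $E^2_{0,i}=\operatorname{coker}s_g$ and $E^2_{1,i}=\ker s_g$ receive no differentials, and must vanish.
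\end{proof}

\subsection{Stable homology}
Let $U$ be the group with generators $[g]$, for $g\in C$, and relations $[g][h][g]^{-1}=[ghg^{-1}]$. Put $\Lambda=\ker(U\to M)$. By \cite[\S2]{Wood}, $\Lambda$ is central, $U^{\mathrm{ab}}=\Z^{C/M}$, and there is an exact sequence
\begin{equation}\label{eq:Lambda}
\HH_2(M,\Z)\to\Lambda\to\Z^{C/M}\to M^{\mathrm{ab}}\to0.
\end{equation}
In particular $\Lambda$ is finitely generated, and the commutator subgroup $U'$ is finite.

For a $\CC U$-module $V$, let $\mathcal K(C,V)$ be the complex with terms $\CC[C]^{\otimes j}\otimes V$, for $j\ge0$, and differential defined recursively by
\begin{equation}\label{eq:rack}
d(g\otimes w)=w-[g]w-g\otimes dw.
\end{equation}
Here $U$ acts diagonally. If $U'$ acts trivially on $V$, the same formula defines $\mathcal K(C/M,V)$. The next lemma is a variant of the computation of rack cohomology by Etingof--Gra\~na \cite{EG}.

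\begin{lemma}\label{lem:rack}
The map $\mathcal K(C,V)\to\mathcal K(C/M,V_{U'})$ is a quasi-isomorphism. If $V$ is finitely generated and $V_U=0$, then both complexes are acyclic.
\end{lemma}

\begin{proof}
By \eqref{eq:rack}, $U$ acts trivially on the homology of both complexes. Suppose first that $V$ is simple. It is finite-dimensional, since $\CC U$ is finite over the central subalgebra $\CC\Lambda$, and $\Lambda$ acts on it by a character. If this character is non-trivial, then both complexes are acyclic. Otherwise $U$ acts through $M$, and we may compute homology after taking $M$-coinvariants. There \eqref{eq:rack} becomes $d(g\otimes w)=-g\otimes dw$. For both complexes, compatibly, this gives $\HH_0=V_M$ and $\HH_j=\CC[C/M]\otimes\HH_{j-1}$. So the first claim holds for simple $V$.

In general the cone is $P\otimes_{\CC U}V$, for a fixed bounded below complex $P$ of finitely generated projective modules. If $P$ were not acyclic, its lowest homology would have a simple quotient. The cone for the dual simple module would then not be acyclic. Hence $P$ is contractible, which proves the first claim.

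Let $I$ be the augmentation ideal of $\CC U^{\mathrm{ab}}$. Under the last hypothesis, Nakayama's lemma shows that an element of $1+I$ kills $V_{U'}$. Since $I$ kills the homology, the homology is zero.
\end{proof}

Fix $o_0\in O$ and put $s=\prod_{g\in C}s_g^m$, at $o_0$. It inserts a cluster with trivial total monodromy, and so commutes up to homotopy with all stabilisation maps. \emph{Stable} components and homology are the colimits along $s$. The multidegree of a stable component lies in $\Z^{\pi_0(\cC)}$. The image of $s$ consists of connected lifts. By Proposition~\ref{prop:stability}, all stabilisation maps are therefore invertible on stable homology, and there are finitely many stable components of each multidegree.

\begin{lemma}\label{lem:unipotent}
On the stable homology of the coloured configuration spaces, the stabilisation maps commute and are invertible. If $s'$ and $s''$ add points in the same sector $c$, then $s''(s')^{-1}$ is unipotent in each homological degree.
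\end{lemma}

\begin{proof}
Commutativity is clear. Fix large values of the coordinates other than $n_c$, and consider $\bigoplus_{n_c}\HH_i(\Conf_{\un}(\Sigma))$. Let $\partial$ be the transfer which sums over all ways of deleting a point in the sector $c$. Then $\partial s'-s'\partial=\partial s''-s''\partial=1$, and $\partial$ is locally nilpotent. So $s'$ is injective and the space equals $\bigoplus_j(s')^j\ker\partial$. Finite coverings are surjective on homology, so Proposition~\ref{prop:stability} shows that $s'$ is surjective for large $n_c$. Thus $\ker\partial$ is concentrated in finitely many $n_c$. The operator $s'-s''$ raises $n_c$ and commutes with $\partial$ and $s'$, so it is nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
The map is surjective by transfer. By Proposition~\ref{prop:stability} it suffices to show that each stable component has the same stable homology as the coloured configuration space below it. For a disc this is \cite[Thm.~1.4.2]{LL1}, which states that the conclusion of Theorem~\ref{thm:homology} holds for the disc once all $n_c$ are large in terms of $i$ and $C$. We argue by induction on $-\chi(\Sigma)$.

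Choose a non-separating arc $\eta$ with endpoints in $\partial\Sigma\setminus O$, and add its initial point $o$ to $O$. Let $\Sigma'$ be the surface cut along $\eta$. Both copies of $o$ are base points, so every boundary circle of $\Sigma'$ has one. Let $L_g$ and $R_g$ be the stabilisation maps of $\Hur(\Sigma')$ which insert a point from the left and right copies of $\eta$.

Filter $\Hur(\Sigma)$ by the number $j$ of points on $\eta$. The $j$th stratum has codimension $j$ and trivial normal bundle. A lift in it is freely specified by the positions of these points, their labels $g_1,\dots,g_j$ read from $o$ along the left of $\eta$, and a lift on $\Sigma'$. We obtain a spectral sequence, compatible with $s$, with
\[
E^1_{j,i}=\CC[C]^{\otimes j}\otimes\HH_i(\Hur(\Sigma')),\qquad d^1=\sum_l(-1)^{l-1}(d^R_l-d^L_l).
\]
Here $d_l^R$ and $d_l^L$ push the $l$th point off $\eta$ to the right and to the left. The first leaves the other labels unchanged. We name the two sides so that the second replaces $g_{l'}$ by $g_lg_{l'}g_l^{-1}$ for $l'>l$.

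Pass to stable homology. Change coordinates by applying to the last tensor factor the invertible operator which pushes all $j$ points to the right. The order of pushing is immaterial. So in the new coordinates $d_l^R$ just deletes $g_l$, while $d_l^L$ deletes $g_l$, conjugates the later labels and applies $L_{g_l}R_{g_l}^{-1}$. The identity $d_1^Ld_1^L=d_1^Ld_2^L$ says that $[g]\mapsto L_gR_g^{-1}$ is an action of $U$.

For a stable component $Z$, the $i$th row of $E^1$ is therefore $\mathcal K(C,V)$, where $V$ is the stable $\HH_i$ of the open stratum of $Z$. For the configuration space below $Z$ we similarly obtain $\mathcal K(C/M,\bar V)$. In both cases $E^2_{0,0}=\CC$, so $U$ permutes the stable components of the open stratum transitively.

Choose such a component for $Z$. Let $J\subset U$ be its stabiliser, and $\bar J\supset J$ the stabiliser of its multidegree on $\Sigma'$. The index $[\bar J:J]$ is finite. By induction, this component has the same stable $\HH_i$ as the configuration space below it; call this group $H$. Then $V\to\bar V$ is the natural surjection $\operatorname{Ind}_J^UH\to\operatorname{Ind}_{\bar J}^UH$. Its kernel is $\operatorname{Ind}_{\bar J}^U(H\otimes I)$, where $I=\ker(\CC[\bar J/J]\to\CC)$.

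By Lemma~\ref{lem:unipotent}, $\bar J$ acts on $H$ by commuting unipotent operators. Since $I_{\bar J}=0$, it follows that $(H\otimes I)_{\bar J}=0$. So the kernel has no $U$-coinvariants. By Lemma~\ref{lem:rack} the two spectral sequences agree from $E^2$ on.
\end{proof}

\begin{lemma}\label{lem:betti}
A covering of degree $k$ of the space of $n$ unordered points of $\Sigma$ has total Betti number at most $2^{n+1-\chi(\Sigma)}k$.
\end{lemma}

\begin{proof}
For a disc, use the Fox--Neuwirth decomposition into at most $2^n$ open cells (see \cite{ETW}). In general, filter by the number $j$ of points on $\eta$ as above. Induction gives the bound $\sum_{j\ge0}2^{n-j-\chi(\Sigma)}k$.
\end{proof}

\section{Components of Hurwitz schemes}\label{sec:comp}

\subsection{Marked central extensions}\label{sec:marked}
We adapt the lifting invariant of \cite{EVW12,Wood}. For untwisted covers of surfaces of higher genus, see \cite{Sam}.

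Let $\Pi$ be a free group with a map to $Q$, and put $\cE=E\times_Q\Pi$. Then $\cE\cong M\rtimes\Pi$ acts on $C$, on $U$ and on $\Lambda$. A \emph{marking} of a central extension $1\to A\to\tilde\cE\to\cE\to1$ is a conjugation-equivariant section over $C$. Let $\Lambda_\Pi$ denote the coinvariants, and put
\[
T=\ker\bigl(\Lambda_\Pi\to\Z^{C/\cE}\bigr).
\]

\begin{lemma}\label{lem:marked}
Marked central extensions of $\cE$ by $A$ are classified by $\Hom(\Lambda_\Pi,A)$. If $A$ is divisible, the classes in $\HH^2(\cE,A)$ which admit a marking form the group $\Hom(T,A)$. The group $T$ is finite and killed by $m^2$.
\end{lemma}

\begin{proof}
A marking gives an equivariant homomorphism $U\to\tilde\cE$, which restricts to an invariant map $\chi:\Lambda\to A$. The preimage $\tilde M$ of $M$ is the pushout of $U$ along $\chi$. Since $\Pi$ lifts to $\tilde\cE$, we have $\tilde\cE\cong\tilde M\rtimes\Pi$, with the action determined by the marking. Conversely, this construction gives a marked extension for every invariant $\chi$. The markings of the split extension give exactly the $\chi$ which factor through $\Z^{C/\cE}$. This proves the first two claims.

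By \eqref{eq:Lambda}, the kernel and cokernel of $\Lambda\to\Z^{C/M}$ are killed by $m$. So multiplication by $m^2$ on $\Lambda$ factors equivariantly through this map. This gives the last claim.
\end{proof}

When $p\nmid m$ and $A=\mu$, the same proof applies with $\Pi$ the tame fundamental group of an affine curve over $\bar\F_q$, or the absolute Galois group of its function field. Indeed, homomorphisms from these groups lift through any finite extension with kernel of order prime to $p$.

Now let $O$ have one point on each boundary circle, and put $\Pi=\pi_1(\Sigma,o_0)$. Join $o_0$ to the other base points by paths, and conjugate $\psi$ so that it is trivial on them. Lifts can then be viewed as homomorphisms to $\cE$ over $\Pi$. Orient the boundary loops like the loops around points of $D$, so that the sum of all these loops is null-homologous. Fix elements $\gamma_o\in\cE$ above the boundary loops. Let $\CHur^\gamma_{\un}(\Sigma)$ be the union of the components with boundary monodromies $\gamma_o$.

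Take a marked extension, and fix lifts $\tilde\gamma_o$ of the $\gamma_o$. As $\pi_1(\Sigma\setminus D,O)$ is free, $\varphi$ lifts to a homomorphism $\tilde\varphi$ into $\tilde\cE$. Around each boundary circle and each point of $D$, its monodromy differs from $\tilde\gamma_o$, or from the marked lift, by an element of $A$. Let $\lambda(\varphi)$ be the sum of these elements. Changing $\tilde\varphi$ by a character does not affect it, and it is constant on components.

\begin{proposition}\label{prop:components}
Suppose that $\min_cn_c\ge4m$.
\begin{enumerate}
\item If $\CHur^\gamma_{\un}(\Sigma)$ is non-empty, then its components form a $T$-torsor. For the marked extension given by $\chi$ and for $u\in T$, we have $\lambda(uZ)=\lambda(Z)-\chi(u)$.
\item If it is empty, then there is an $\cE$-invariant character $M\to\Q/\Z$ all of whose extensions $\chi$ to $\cE$ satisfy $\sum_o\chi(\gamma_o)+\sum_cn_c\chi(c)\ne0$.
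\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the set of stable components with boundary monodromies $\gamma_o$, of any multidegree. We show that it is a $\Lambda_\Pi$-torsor. It is non-empty: the boundary loops other than that at $o_0$ are part of a basis of $\Pi$, and inserting points at $o_0$ corrects the remaining one.

The components for a disc with one base point form the monoid with the same presentation as $U$. Inverting $s$ turns it into $U$. So $\Lambda$ acts on $\mathcal T$ by inserting clusters with trivial total monodromy, and $\lambda(uZ)=\lambda(Z)-\chi(u)$ by construction. Dragging such a cluster around a loop conjugates its labels by the monodromy of the loop and changes nothing else. Hence the action factors through $\Lambda_\Pi$. Taking $\chi$ to be the identity of $\Lambda_\Pi$ shows that $\Lambda_\Pi$ acts freely.

For transitivity, cut $\Sigma$ into a disc along $1-\chi(\Sigma)$ arcs with endpoints in $O$ and disjoint interiors. The value of $\varphi$ on each arc lies in a fixed coset of $M$. Moving a point across an arc multiplies this value by the monodromy of the point or its inverse, and leaves the values on the other arcs unchanged. After applying $s$, points with any monodromy in $C$ are available. As $C$ generates $M$, we can give all arcs prescribed values. What remains is a lift on the disc with prescribed boundary monodromy. Its stable components form a fibre of $U\to M$, on which $\Lambda$ is transitive.

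The multidegree $\mathcal T\to\Z^{C/\cE}$ is $\Lambda_\Pi$-equivariant, and by Proposition~\ref{prop:stability} its fibre at $\un$ is $\pi_0(\CHur^\gamma_{\un}(\Sigma))$. This proves (1). For (2), let $\un'$ be the multidegree of an element of $\mathcal T$. The sum in (2) vanishes for $\un'$ and every $\chi$, since the loops sum to zero in homology. If the fibre at $\un$ is empty, then $\un-\un'$ is non-zero in $\operatorname{coker}(\Lambda_\Pi\to\Z^{C/\cE})=(M^{\mathrm{ab}})_\Pi$. Choose a character which detects it.
\end{proof}

\subsection{Hurwitz schemes}\label{sec:schemes}
Until the end of \S\ref{sec:points}, $\cG$ is a tame gerbe with band $M$ of order $m\ge2$, and $C\subset M(-1)$ is a union of sectors which generates $M$. We fix $S$ and $\varphi_S$ as in \S\ref{sec:finer}, and put $Y=X\setminus S$. Tuples $\un$ are indexed by the sectors in $C$, and $|\un|=\sum\nu_cn_c$. In $N(\varphi_S,\un)$ the remaining coordinates are zero.

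The Galois set $C/M$ defines a finite \'etale cover $\cC\to Y$, with one connected component $\cC_c$ for each sector. Let $\Conf_{\un}$ be the $\F_q$-scheme of reduced divisors $D\subset Y$ with a section $D\to\cC$, having $n_c$ geometric points in each geometric component of $\cC_c$. It is smooth and geometrically connected, of dimension $|\un|$.

Let $\mathcal X$ be the root stack of $X$ along $S$ whose order is the prime-to-$p$ part of $|E|$, and let $\mathcal S\subset\mathcal X$ be the reduced preimage of $S$. By Abhyankar's lemma $\psi$ is a $Q$-torsor on $\mathcal X$, and $\varphi_S$ amounts to a lift of $\psi|_{\mathcal S}$ to an $E$-torsor. Let $\Hur_{\un}$ parametrise triples $(D,\varphi,\iota)$. Here $D\in\Conf_{\un}$, the torsor $\varphi$ is a geometrically connected lift of $\psi$ over $\mathcal X\setminus D$ whose local monodromies are given by $D\to\cC$, and $\iota:\varphi|_{\mathcal S}\cong\varphi_S$ is an isomorphism of lifts. Such triples have no automorphisms, so
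\begin{equation}\label{eq:hurN}
\#\Hur_{\un}(\F_q)=N(\varphi_S,\un)\prod_{v\in S}|\Aut\varphi_v|.
\end{equation}

\begin{lemma}\label{lem:compare}
$\Hur_{\un}$ is a finite \'etale cover of $\Conf_{\un}$. Its geometric components and $\ell$-adic cohomology are those of a space $\CHur^\gamma_{\un}(\Sigma)$, compatibly with the maps to configuration spaces. Here $\Sigma$ has genus $g_X$ and $\deg S$ boundary circles, and its sectors are the geometric sectors in $C$.
\end{lemma}

\begin{proof}
Lift $(X,S)$ to $W=W(\bar\F_q)$. The tame torsors $\psi$ and $\varphi_S$ lift uniquely, so the moduli problem is defined over $W$ as well as over $\F_q$. On the tame cover of $X$ defined by $\psi$, a lift is an $M$-cover with a descent datum, and $p\nmid m$. Grothendieck's specialisation theory \cite[Exp.~XIII, \S2]{SGA1} therefore shows that the functor is a finite locally constant sheaf on $\Conf_{\un}$; compare \cite[\S2.4]{EL}.

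The space of $n$ ordered points of $Y_W$ is the complement of a relative normal crossings divisor in a smooth proper $W$-scheme, namely the fibre of $\overline{\mathcal M}_{g_X,\deg S+n}\to\overline{\mathcal M}_{g_X,\deg S}$ \cite{Knu}. For a finite \'etale cover of such a complement, specialisation identifies the cohomology of the two geometric fibres (\cite[Exp.~XIII]{SGA1}, \cite[Prop.~7.7]{EVW16}). Apply this to the pullbacks of both schemes, take invariants under the symmetric group, and embed $W$ in $\CC$.

The embedding fixes a generator of $\hat\Z(1)$, which identifies $M(-1)$ with $M$. Over $\CC$, the datum $\iota$ is a trivialisation at one point of each boundary circle, for which the monodromy is a prescribed element $\gamma_o$. So we obtain the space of \S\ref{sec:marked}, with $Q$ replaced by the geometric monodromy group of $\psi$ and $E$ by its preimage.
\end{proof}

\subsection{Brauer group computations}
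Let $\Pi$ be either $\Gamma_K$ or the tame fundamental group $\pi_1^t(Y)$, and put $\cE=E\times_Q\Pi$. Let $\bar\Pi$ and $\bar\cE$ be the kernels of the degree maps to $\operatorname{Gal}(\bar\F_q/\F_q)=\hat\Z$, and put $\hat M=\Hom(M,\mu)$. The cokernel of $\HH^2(\Pi,\mu)\to\HH^2(\cE,\mu)$ is an extension of subquotients of $\HH^2(M,\mu)$ and $\HH^1(\Pi,\hat M)$, so it is killed by $m^2$. For $\Pi=\Gamma_K$ it is $\Br\cG/\Br K$, by Kummer theory.

A class $\beta\in\HH^2(\cE,\mu)$ is an extension $\tilde\cE$ of $\cE$ by $\mu$, central over $\bar\cE$. For $\gamma\in C$, the lifts of $\gamma:\hat\Z(1)\to M$ to $\tilde\cE$ form a $\mu(-1)$-torsor. The stabiliser $\cE_\gamma$ acts on it by a character, the \emph{residue} of $\beta$; compare \cite[Lem.~6.9]{LS24}. The restriction of $\beta$ to $\bar\cE$ has a marking exactly when all residues factor through the degree. For $\gamma\in c$ we have $\deg\cE_\gamma=\nu_c\hat\Z$.

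\begin{definition}\label{def:brauer}
Let $\bar\cB\subset\HH^2(\bar\cE,\mu)$ be the group of classes which admit a marking, and let $\cB$ be its preimage in the above cokernel. For $\beta\in\cB$ and $\gamma\in c$, let $\partial_c\beta\in\Q/\Z$ be the value of the residue on an element of $\cE_\gamma$ of degree $\nu_c$. For $\ell\in\Q/\Z$ put
\[
\cB_\ell=\{\beta\in\cB:\partial_c\beta=\nu_c\ell\text{ for all sectors }c\subset C\}.
\]
In the introduction, $C$ is the union of the sectors of least weight.
\end{definition}

\begin{lemma}\label{lem:brauer}
There is an exact sequence
\[
0\to\HH^1(\F_q,\hat M^{\bar\Pi})\to\cB\to\bar\cB^{\Frob}\to0,
\]
whose first term has order $|\hat M(K)|$. The group $\cB$ is the same for both choices of $\Pi$, and its order is bounded in terms of $m$.
\end{lemma}

\begin{proof}
The Hochschild--Serre spectral sequence gives
\[
0\to\HH^1(\F_q,\Hom(\bar\cE,\mu))\to\HH^2(\cE,\mu)\to\HH^2(\bar\cE,\mu)^{\Frob}\to0.
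\]
As $\HH^2(\bar\Pi,\mu)=0$, it also gives $\HH^2(\Pi,\mu)=\HH^1(\F_q,\Hom(\bar\Pi,\mu))$. Since $\bar\cE\cong M\rtimes\bar\Pi$, the quotient of $\Hom(\bar\cE,\mu)$ by $\Hom(\bar\Pi,\mu)$ is $\hat M^{\bar\Pi}$. The sequence follows because $\HH^1(\F_q,-)$ is right exact on torsion modules. For a finite module, $\HH^1$ and $\HH^0$ have the same order. Finally, Lemma~\ref{lem:marked} identifies $\bar\cB$ with the dual of $T$, which depends only on $M$, $C$ and the image of $\bar\cE$ in $\Aut M$. The five lemma gives the independence of $\Pi$.
\end{proof}

We represent elements of $\cB$ by extensions for $\Pi=\pi_1^t(Y)$. For $\varphi_v\in\cG[K_v]$, the lifts to $\tilde\cE$ of the restriction of $\varphi_v$ to inertia form a $\mu(-1)$-torsor. The Frobenius at $v$ acts on it as translation by $\inv_v\beta(\varphi_v)$. This is the usual description of the local invariant as a residue, and it fixes our sign convention. In particular, for $v\notin S$,
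\begin{equation}\label{eq:inv}
\inv_v\beta(\varphi_v)=
\begin{cases}
0&\text{if $\varphi_v$ is unramified},\\
(\deg v/\nu_c)\,\partial_c\beta&\text{if $\varphi_v$ has type $c\subset C$}.
\end{cases}
\end{equation}
Put
\[
\langle\beta\rangle=\sum_{v\in S}\inv_v\beta(\varphi_v)+\sum_cn_c\partial_c\beta,
\qquad
\kappa(\varphi_S,\un)=\frac1{|\hat M(K)|}\sum_{\beta\in\cB}e(\langle\beta\rangle).
\]
By global reciprocity, $\langle\cdot\rangle$ is a well-defined homomorphism on $\cB$. The function $\kappa$ is bounded in terms of $m$, and is $m^2$-periodic in each $n_c$.

\begin{theorem}\label{thm:fixed}
If $\min_cn_c\ge4m$, then Frobenius fixes exactly $\kappa(\varphi_S,\un)$ geometric components of $\Hur_{\un}$.
\end{theorem}

\begin{proof}
We first restate the invariant $\lambda$ without choices. Take an extension representing $\bar\beta\in\bar\cB$. For a geometric sector $c'$, let $\cL_{c'}$ be the set of its markings over $c'$. For $x\in S(\bar\F_q)$, let $\cL_x$ be the set of lifts of the restriction of $\varphi_S$ to the inertia group at $x$. These are $\mu(-1)$-torsors. Form the sum of torsors
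\[
\cL=\sum_x\cL_x+\sum_c\sum_{c'\subset c}n_c\cL_{c'}.
\]
For a geometric point $(D,\varphi,\iota)$, lift $\varphi:\pi_1^t(Y_{\bar\F_q}\setminus D)\to\bar\cE$ to the extension. Restricting to the inertia groups, and using $\iota$, gives an element of each summand. Their sum $\lambda\in\cL$ does not depend on the lift, because the residues of a class in $\HH^1(Y_{\bar\F_q}\setminus D,\mu)$ add up to zero. Specialisation takes loops around punctures to generators of inertia. So, after choosing origins in the torsors, $\lambda$ becomes the invariant of \S\ref{sec:marked} under Lemma~\ref{lem:compare}.

Suppose that the extension comes from $\beta\in\cB$. Then Frobenius acts on $\cL$, and $\lambda$ is equivariant. Frobenius permutes the $\cL_x$ above $v$ cyclically, and its power of exponent $\deg v$ translates each of them by $\inv_v\beta(\varphi_v)$. Similarly its power of exponent $\nu_c$ translates each $\cL_{c'}$ by $\partial_c\beta$. Hence Frobenius acts on $\cL$ as translation by $\langle\beta\rangle$.

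Assume that $\Hur_{\un}$ is non-empty. By Proposition~\ref{prop:components}(1), its geometric components form a torsor under the dual of $\bar\cB$, the difference of two components being $\bar\beta\mapsto\lambda(Z)-\lambda(Z')$. This description is canonical. So Frobenius acts by an affine map, with linear part contragredient to its action on $\bar\cB$. Such a map has $|\bar\cB^{\Frob}|$ fixed points if $\Frob(Z)-Z$ is orthogonal to $\bar\cB^{\Frob}$, and none otherwise. Now $\lambda(\Frob Z)-\lambda(Z)=\langle\beta\rangle$. By Lemma~\ref{lem:brauer}, the number of fixed components is therefore $|\cB|/|\hat M(K)|$ if $\langle\cdot\rangle$ vanishes, and zero otherwise. This number is $\kappa$.

Assume that $\Hur_{\un}$ is empty. Extend the character of Proposition~\ref{prop:components}(2) to $\chi:\bar\cE\to\mu$. Let $\beta$ be the image of the class in $\HH^1(\F_q,\Hom(\bar\cE,\mu))$ with value $\chi$ at Frobenius. Its extension has a splitting over $\bar\cE$ which Frobenius changes by $\pm\chi$. This splitting gives an element of every summand of $\cL$. Frobenius moves their sum by the non-zero quantity of Proposition~\ref{prop:components}(2), up to sign. So $\langle\beta\rangle\ne0$ and $\kappa=0$.
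\end{proof}

\section{Counting}\label{sec:count}

\subsection{Point-counting on Hurwitz spaces}\label{sec:points}
In the next two statements the implied constants depend only on $X$ and $m$. In particular they do not depend on $\psi$, $S$ or $\varphi_S$.

\begin{proposition}\label{prop:count}
For all $\un$ we have
\[
\#\Hur_{\un}(\F_q)=\kappa(\varphi_S,\un)\,\#\Conf_{\un}(\F_q)
+O\bigl((2m)^{|\un|+\deg S}q^{|\un|-\min_cn_c/(4m)}\bigr).
\]
\end{proposition}

\begin{proof}
Put $n=|\un|$ and $r=2g_X+\deg S-1$. A lift with given branch points and boundary monodromies is determined by $n$ labels and its values on $r$ arcs. So $\Hur_{\un}$ has degree at most $m^{n+r}$ over the uncoloured configuration space, which has $O(q^n)$ rational points. Likewise $\Conf_{\un}$ has degree at most $m^n$. If $\min n_c<4m$, the error term therefore absorbs both other terms.

Otherwise consider the finite \'etale surjection $\Hur_{\un}\to\pi_0\times\Conf_{\un}$, where $\pi_0$ is the finite scheme of geometric components. By Theorem~\ref{thm:fixed} the target has $\kappa\,\#\Conf_{\un}(\F_q)$ points. The trace map on $\HH_c^{2n-i}$ is surjective. By Theorem~\ref{thm:homology}, Lemma~\ref{lem:compare} and Poincar\'e duality, it is bijective for $i\le\min n_c/(2m)-2$. The kernels have total dimension at most $(2m)^{n+r}$, by Lemma~\ref{lem:betti}. Frobenius has eigenvalues of modulus at most $q^{n-i/2}$ on $\HH_c^{2n-i}$ \cite{Del}. Now apply the trace formula.
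\end{proof}

For $v\notin S$, let $m_c(v)$ be the number of points of $\cC_c$ above $v$ with the same residue field as $v$. By the definition of $\Conf_{\un}$,
\[
F(\ut):=\sum_{\un}\#\Conf_{\un}(\F_q)\prod_ct_c^{\nu_cn_c}=\prod_{v\notin S}\Bigl(1+\sum_cm_c(v)t_c^{\deg v}\Bigr).
\]
A local lift at $v\notin S$ is an element $\gamma\in M(-1)$ together with an element of $\cE_\gamma$ above $\Frob_v$. The orbit--stabiliser theorem gives the mass formulas
\begin{equation}\label{eq:mass}
\sum_{\varphi_v\text{ unramified}}\frac1{|\Aut\varphi_v|}=1,
\qquad
\sum_{\varphi_v\text{ of type }c}\frac1{|\Aut\varphi_v|}=m_c(v).
\end{equation}

\begin{lemma}\label{lem:conf}
Let $q\ge(2m)^4$. Then $F(\ut)\prod_c(1-(qt_c)^{\nu_c})$ is holomorphic and $O(2^{\deg S})$ on the polydisc $|t_c|\le q^{-3/4}$. If $C$ has $b$ sectors, then
\begin{equation}\label{eq:R}
R:=\lim_{t\to1/q}(1-qt)^bF(t,\dots,t)
=(\zeta_X^*)^b\prod_{v\in S}(1-q_v^{-1})^b\prod_{v\notin S}(1-q_v^{-1})^b\Bigl(1+\sum_c\frac{m_c(v)}{q_v}\Bigr)>0.
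\end{equation}
\end{lemma}

\begin{proof}
On the polydisc, the Euler factors of $F(\ut)/\prod_c\zeta_{\cC_c}(t_c)$ are $1+O(q_v^{-3/2})$. So this quotient is holomorphic and uniformly bounded. The curve $\cC_c$ has $\nu_c$ geometric components. Hence $(1-(qt)^{\nu_c})\zeta_{\cC_c}(t)$ is a polynomial whose inverse roots have modulus at most $q^{1/2}$. As $\cC\to Y$ is tame, these polynomials have total degree at most $m(2g_X+\deg S)$. The first claim follows, since $(1+q^{-1/4})^m\le2$.

Up to an error $O_{\cC}(q^{j/2})$, the sum $\sum_{\deg v=j}m_c(v)$ is $\nu_cq^j/j$ if $\nu_c\mid j$, and zero otherwise. So $\sum_v(m_c(v)-1)/q_v$ converges when ordered by degree. Abel's theorem, applied to $\log(F/\zeta_X^b)$, gives \eqref{eq:R}.
\end{proof}

\subsection{Multi-height counting}
We return to the gerbe $\cG$ with band $G$ of Theorem~\ref{thm:main}. Implied constants may now depend on the data of \S\ref{sec:finer}.

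Let $C$ be any non-empty union of sectors, and $M$ the normal subgroup of $E$ which it generates. A lift $\varphi$ is geometrically connected if and only if $\theta=\varphi\bmod M$ is geometrically connected and $\varphi$ is geometrically connected as a point of $\cG_\theta$. For such $\theta$, the groups $E\times_{E/M}\Gamma_K$ and $E\times_Q\Gamma_K$ have the same image in $E\times\hat\Z$. Indeed, both images contain $G\times0$, and they agree modulo this subgroup. So the sectors in $C$, and their numbers $\nu_c$, are the same for $\cG_\theta$ as for $\cG$.

A \emph{frame} $\fs=(\theta,S',\varphi')$ consists of
\begin{itemize}
\item a finite set of places $S'\supset S$;
\item a geometrically connected lift $\theta$ of $\psi$ to $E/M$, unramified outside $S'$, taken from a fixed set of representatives of the conjugacy classes;
\item an element $\varphi'\in\prod_{v\in S'}\cG_\theta[K_v]$ which maps to $\varphi_S$ on $S$, and which as a point of $\cG$ is ramified, of type not in $C$, at every place of $S'\setminus S$.
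\end{itemize}
Its \emph{degree} is the tuple $\uk=(k_c)_{c\not\subset C}$ for which the places of $S'\setminus S$ of type $c$ have total degree $\nu_ck_c$. Its \emph{weight} is $\wt(\fs)=|\Aut\theta|^{-1}\prod_{v\in S'}|\Aut\varphi'_v|^{-1}$. We attach the index $\fs$ to the objects of \S\S\ref{sec:schemes}--\ref{sec:points} formed from $(\cG_\theta,C,S',\varphi')$. Sorting lifts by their frames and using \eqref{eq:hurN} gives, for $\un$ indexed by the sectors in $C$,
\begin{equation}\label{eq:frames}
N(\varphi_S,(\un,\uk))=\sum_{\deg\fs=\uk}\wt(\fs)\,\#\Hur^{\fs}_{\un}(\F_q).
\end{equation}

There are $O(q^{|\uk|})$ choices of $S'$. The group $\pi_1^t(X\setminus S')$ is topologically generated by $2g_X+\deg S'$ elements, so there are $O(|G/M|^{|\uk|})$ choices of $\theta$. A tame local Galois group has two generators, so $\sum_{\varphi'_v}1/|\Aut\varphi'_v|\le|M|$ at each place. Hence
\begin{equation}\label{eq:weight}
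\sum_{\deg\fs=\uk}\wt(\fs)\ll(q|G|)^{|\uk|}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
For $\un$ indexed by all sectors put $A(\un)=q^{-|\un|}N(\varphi_S,\un)$, and set $A(\un)=0$ if a coordinate is negative. Let $\nabla_cA(\un)=A(\un)-A(\un-|G|^21_c)$. We claim that
\begin{equation}\label{eq:onedirection}
\nabla_cA(\un)\ll(2|G|^2)^{|\un|}\,q^{-n_c/(4|G|)}.
\end{equation}
Apply \eqref{eq:frames} with $C=c$, and then Proposition~\ref{prop:count}. By \eqref{eq:weight}, the error terms contribute $O(|G|^{|\uk|}(2|G|)^{|\un|}q^{-n_c/(4|G|)})$. The set of frames does not depend on $n_c$, and each $\kappa_\fs$ is bounded and $|G|^2$-periodic in $n_c$. By Lemma~\ref{lem:conf} and Cauchy's estimate, consecutive values of $q^{-\nu_cn_c}\#\Conf^\fs_{n_c}(\F_q)$ differ by $O(2^{|\uk|}q^{-n_c/4})$. So the main terms contribute $O((2|G|)^{|\uk|}q^{-n_c/4})$. This proves \eqref{eq:onedirection}.

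Given $\un$, choose $c$ with $n_c$ maximal. Then $n_c\ge|\un|/|G|$, since $\sum\nu_c<|G|$. The operators $\nabla_c$ commute. Use \eqref{eq:onedirection} for this $c$, and the triangle inequality for the others. As $q^\delta\ge4|G|^2$, we get
\[
\Bigl(\prod_c\nabla_c\Bigr)A(\un)\ll(2|G|^2)^{|\un|}q^{-2\delta|\un|}\le(2q^\delta)^{-|\un|}.
\]
The left side is the coefficient of $\prod_c(qt_c)^{\nu_cn_c}$ in the series of the theorem.
\end{proof}

The error in Proposition~\ref{prop:count} is small only if the $n_c$ are comparable. Theorem~\ref{thm:multi} removes this restriction.

\begin{corollary}\label{cor:limit}
We have $N(\varphi_S,(\un,\uk))\ll q^{|\un|+|\uk|}$ uniformly. For fixed $C$ and $\uk$, as $\min_{c\subset C}n_c\to\infty$,
\[
N(\varphi_S,(\un,\uk))=\sum_{\deg\fs=\uk}\wt(\fs)\,\kappa_\fs(\un)\,\#\Conf^\fs_{\un}(\F_q)+o(q^{|\un|}).
\]
\end{corollary}

\begin{proof}
The value of $A$ at a tuple is the sum of the absolutely summable function $(\prod\nabla_c)A$ over the tuples which are coordinatewise at most it and congruent to it modulo $|G|^2$. So $A$ is bounded, and $A(\un,\uk)$ has a limit as $\min n_c\to\infty$ in each residue class modulo $|G|^2$. By Lemma~\ref{lem:conf}, the same holds for the stated main term divided by $q^{|\un|}$.

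We may therefore compare the limits along tuples with $n_c=j+O(1)$ for all $c\subset C$. There are finitely many frames of degree $\uk$. By \eqref{eq:frames} and Proposition~\ref{prop:count}, the normalised difference is $O_{\uk}((2|G|)^{|G|j}q^{-j/(4|G|)})$. This tends to zero by our bound on $q$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By additivity we may assume, except for the last assertion, that $\prod_{v\in S}\Omega_v=\{\varphi_S\}$. Up to a power of $u$, the series $Z(u)=\sum_dN(d)u^d$ is obtained from $\sum N(\varphi_S,\un)\prod t_c^{\nu_cn_c}$ by putting $t_c=u^{f(c)}$. By Theorem~\ref{thm:multi}, the function
\[
Z(u)\prod_c\bigl(1-(qu^{f(c)})^{\nu_c|G|^2}\bigr)
\]
is holomorphic on a neighbourhood of the disc $|u|\le q^{-(1-\delta)a}$. Subtract the principal parts of $Z$ in this disc and apply Cauchy's estimate. This gives the expansion of $N(d)$, with the stated degrees and periods. It also shows that the coefficient of $d^{b-1}$ in $P_{1/a}$ is
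\[
\frac1{(b-1)!}\sum_{\alpha\in\Q/\Z}e(d\alpha)L_\alpha,
\qquad
L_\alpha=\lim_{r\to1^-}(1-r)^bZ\bigl(re(-\alpha)q^{-a}\bigr).
\]

To compute $L_\alpha$, let $C$ be the union of the sectors of least weight and put $u=re(-\alpha)q^{-a}$. Write $Z=\sum_{\uk}Z_{\uk}$ according to the degree of the frame. Corollary~\ref{cor:limit} gives, uniformly in $r$,
\[
(1-r)^b|Z_{\uk}(u)|\ll\prod_{c\not\subset C}q^{(1-af(c))\nu_ck_c}.
\]
This is summable over $\uk$, since $af(c)>1$ for $c\not\subset C$. So we may take the limit for each $\uk$ separately.

For fixed $\uk$, the error in Corollary~\ref{cor:limit} is $O(q^{|\un|})$, and is $o(q^{|\un|})$ as $\min n_c\to\infty$. It therefore contributes $o((1-r)^{-b})$ to $Z_{\uk}(u)$. By the definition of $\kappa$, the main term of a frame $\fs=(\theta,S',\varphi')$ contributes
\[
\frac{\wt(\fs)}{|\hat M_\theta(K)|}\sum_{\beta\in\cB(\cG_\theta)}F_\fs(\ut)\prod_{v\in S'}e(\inv_v\beta(\varphi'_v))\,u^{h_v(\varphi'_v)},
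\qquad t_c^{\nu_c}=e(\partial_c\beta)\,u^{\nu_c/a}.
\]
Here $(qt_c)^{\nu_c}=e(\partial_c\beta-\nu_ca^{-1}\alpha)\,r^{\nu_c/a}$. By Lemma~\ref{lem:conf}, $(1-r)^bF_\fs(\ut)$ tends to $a^bR_\fs$ if $\beta\in\cB_{a^{-1}\alpha}$, and to zero otherwise. Thus $L_\alpha=\sum_{\uk}\sum_{\deg\fs=\uk}L_\alpha(\fs)$, where
\[
L_\alpha(\fs)=\frac{a^b\wt(\fs)R_\fs}{|\hat M_\theta(K)|}\sum_{\beta\in\cB_{a^{-1}\alpha}(\cG_\theta)}\ \prod_{v\in S'}\frac{e\bigl(\inv_v\beta(\varphi'_v)-\alpha h_v(\varphi'_v)\bigr)}{q^{ah_v(\varphi'_v)}}.
\]
The set $\cB_{a^{-1}\alpha}$ is empty unless $a^{-1}\nu|G|^2\alpha=0$. If it is non-empty, it is a coset of the group $\cB_0$. Character orthogonality then gives $|L_\alpha(\fs)|\le L_0(\fs)$. As $L_0$ is finite, the sum over frames converges absolutely, and we may group its terms by $\theta$.

Fix $\theta$ and $\beta\in\cB_{a^{-1}\alpha}(\cG_\theta)$. Let $S_\theta$ consist of $S$ and the places ramified in $\theta$. By Lemma~\ref{lem:brauer} we may represent $\beta$ over $X\setminus S_\theta$. Consider the local sum in $\hat\tau_{\theta,\alpha}(\beta)$ at a place $v\notin S_\theta$. By \eqref{eq:inv} and \eqref{eq:mass}, the lifts which are unramified or of type in $C$ contribute $1+\sum_cm_c(v)/q_v$. This is the factor in \eqref{eq:R}. The other lifts contribute $O(q_v^{-1-a})$ in absolute value, which is summable over $v$.

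We can therefore expand $\hat\tau_{\theta,\alpha}(\beta)$ according to the lifts chosen at $S_\theta$ and the finitely many further places where one of these other lifts is chosen. The terms correspond exactly to the frames with first entry $\theta$. By \eqref{eq:R},
\[
\sum_{\fs=(\theta,S',\varphi')}L_\alpha(\fs)=\frac{a^b}{|\Aut\theta|\,|\hat M_\theta(K)|}\sum_{\beta\in\cB_{a^{-1}\alpha}(\cG_\theta)}\hat\tau_{\theta,\alpha}(\beta).
\]
This proves \eqref{eq:constant}.

The mean of \eqref{eq:constant} is $L_0/(b-1)!$. If it is positive, there are lifts satisfying the local conditions. Conversely, suppose that $\varphi$ satisfies them and that $\varphi\bmod M$ is geometrically connected. Let $\fs$ be its frame. Global reciprocity and \eqref{eq:inv} give $\sum_{v\in S'}\inv_v\beta(\varphi_v)=0$ for all $\beta\in\cB_0$. Hence $L_0\ge L_0(\fs)>0$. For the weights $f=1$ we have $M=G$, so this applies to any $\varphi$ satisfying the local conditions, and shows that a geometrically connected one exists. Applying the argument to that lift treats every $f$.
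\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Apply Theorem~\ref{thm:main} with $Q=1$, no local conditions, and $h_v=f(\rho_v)\deg v$ at every ramified place. Geometric connectedness gives $\Aut\varphi=Z(G)$, $\Aut\theta=Z(G/M)$ and $\hat M_\theta(K)=\Hom(M/[G,M],\F_q^\times)$. The mean of \eqref{eq:constant} is its term with $\alpha=0$. By character orthogonality, $\sum_{\beta\in\cB_0}\hat\tau_{\theta,0}(\beta)$ is $|\cB_0|$ times the volume of the Brauer--Manin set. The mean is positive because the trivial homomorphism is a lift.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Up to a constant factor, we are counting surjections $\varphi:\Gamma_K\to G$, with the index as weight function. Sort them by the normal subgroup $G_0=\varphi(\Gamma_{K\bar\F_q})$ and the surjection $\psi:\hat\Z\to G/G_0$. There are finitely many such pairs, and those with $G_0=1$ contribute finitely many $\varphi$. For each other pair, the $\varphi$ are the geometrically connected points of a tame gerbe with band $G_0$. Theorem~\ref{thm:main} applies to it, with exponent at most $a$. All contributions are non-negative, and that of $G_0=G$ has exponent $a$ and a leading coefficient of positive mean.
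\end{proof}

\end{document}
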